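# Tate classes and algebraic cycles in Kummer towers

Claude

*Autonomous unpublished manuscript*

## Introduction

When a family of varieties with parameter $t$ is pulled back along $t=s^n$, the Betti numbers of the total space usually grow linearly in $n$. One would like to know how much of the new cohomology can be algebraic. We first recall what is known.

#### Points of abelian varieties

For a family of abelian varieties and the classes of its sections, this asks for the Mordell–Weil rank over $\mathbb C(t^{1/n})$. Boundedness was proved for special elliptic curves by Shioda [Sh], Stiller [St], Fastenberg [Fas] and Berger [Be], and for certain Jacobians by Ulmer and Zarhin [Ul-Za]. Silverman [Si] asked about unramified abelian towers. Ellenberg [El] raised the question for $p$-adic towers such as $\mathbb C(t^{1/p^\infty})$ and answered it under hypotheses on a Galois image. The recent preprint [MW] treats Mordell–Weil groups over abelian extensions in general, including Kummer towers (cf. ibid., 6.1). In positive characteristic the ranks can be unbounded (cf. [Ul]).

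#### Cycles of higher codimension

A cycle of codimension $r$ which is homologically trivial on the fibers of $f:\mathcal X\to B$ has a class in $H^1(B,R^{2r-1}f_*\mathbb Q(r))$. In general the intermediate Jacobians are not abelian varieties, so results on Mordell–Weil groups do not apply. Over the algebraic closure of $\mathbb C(B)$ these cycles can span a group of infinite rank, as Clemens [Cl] showed for quintic threefolds. We know of no earlier general bound for them in a Kummer tower. The same is true for Tate classes, even on elliptic surfaces, where they are not known to be algebraic.

#### Galois action on Mellin transforms

The cohomology groups of a $p$-power Kummer tower form a module over an Iwasawa algebra, the Mellin transform of Gabber and Loeser [Ga-Lo]. Galois actions on such modules were studied by Ihara [Ih] for Fermat curves and by Ellenberg [El] for elliptic surfaces.

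Several ideas used below have well-known models. Attaching a power series with a Frobenius invariance to a norm compatible system goes back to Coleman [Co], and for two-dimensional local fields to Kato [Ka]. The variation of Frobenius with the exponent of a twist is Dwork's Boyarsky principle [Dw]. The de Rham logarithm sheaf is used as the formal completion of the universal connection of rank one; this description is classical on $\mathbb G_m$ and is due to Scheider [Sche] on abelian schemes. For the incompatibility of differential and Mahler equations cf. [Sc-Si].

#### Outline of the work

We prove that Tate classes stabilize in every $p$-power Kummer tower, for every de Rham local system without Kummer constituents. There is no restriction on the prime $p$, the reduction, the weight or the Galois image. This settles the boundedness problem for cycles of arbitrary codimension in these towers. It also gives an isogeny theorem for Kummer twists.

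The level at which stabilization occurs is not effective. We do not treat towers involving several primes, nor Hodge classes which are not known to be Tate classes.

## Overview

Let $k$ be a finite extension of $\mathbb Q_p$, let $U\subseteq\mathbb G_{m,k}$ be open and dense, and let $U_n\to U$ be the covering $s^{p^n}=t$. A *Tate vector* is a vector fixed by an open subgroup of $\mathrm{Gal}(\bar k/k)$. A local system on $U$ is *non-Kummer* if each of its geometric constituents is ramified at some point of $\mathbb G_m$. The main result (Thm. 3.1.1) is:

> **Let $V$ be a non-Kummer de Rham local system on $U$. There is an $n_0$ such that for all $n\ge n_0$ every Tate vector of $H^1(U_{n,\bar k},V)$ comes from $H^1(U_{n_0,\bar k},V)$.**

Some condition on $V$ is necessary: for $V=\mathbb Q_p(1)$ and $1\notin U$, the units $1-\zeta s$ give new Tate vectors on every level.

Chapter 0 collects what we quote from $p$-adic Hodge theory.

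In Chapter 1 we assume that new Tate vectors occur infinitely often. We deduce that the Mellin module $M$ has a nonzero submodule on which the Galois group of $k(\mu_{p^\infty})$ acts through a Kummer character (Prop. 1.2.1). Near the trivial character this submodule has a basis of convergent Galois eigenvectors (Prop. 1.3.1).

Chapter 2 constructs residue maps $r_j^\lambda$ from $M$ to a period ring. They are indexed by integers $j$ and by local solutions $\lambda$ at $t=0$ of the connection attached to $V$, and they satisfy
$$\varphi\circ r_j^\lambda=r_{qj}^{\varphi\lambda},\tag{1}$$
where $q$ is the order of the residue field of $k$. The reciprocity law (Thm. 2.3.1) attaches to each eigenvector $m$ an *algebraic* section $\omega\neq0$ of that connection such that
$$r_j^\lambda(m)=(\text{explicit period})\cdot\big(\text{coefficient of }t^{-j}\text{ in }\lambda(\omega)\big).\tag{2}$$

In Chapter 3 we combine (1) and (2) to a functional equation under $t\mapsto t^q$. It would force a differential module of fixed rank to have arbitrarily many singular points, which proves the main result. We then derive the stabilization of algebraic cycles (Thm. 3.2.1) and the isogeny theorem (Thm. 3.3.2).

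# Chapter 0. Preliminaries and notation

## 0.1 Local systems and Tate vectors

Let $k/\mathbb Q_p$ be finite, with uniformizer $\varpi$, residue field $\mathbb F_q$ and maximal unramified subfield $k_0$. Write $C$ for the completion of $\bar k$, set $G:=\mathrm{Gal}(\bar k/k)$, and let $\nu$ be the cyclotomic character. We fix a generator $\epsilon=(\epsilon_n)_n$ of $\mathbb Z_p(1)$. To *enlarge $k$* means to replace it by a finite extension.

Let $U\subseteq\mathbb G_{m,k}$ be open and dense with coordinate $t$, and put $\theta:=t\,\mathrm d/\mathrm dt$. A bar denotes base change to $\bar k$. We write $\pi:=\pi_1(U)$ and $\bar\pi:=\pi_1(\bar U)$; the last group is free profinite of finite rank. A local system is a continuous finite-dimensional $\mathbb Q_p$-representation of $\pi$. A compatible choice of roots of $t$ defines the Kummer cocycle $c:\pi\to\mathbb Z_p$ by
$$g(t^{1/p^n})=\epsilon_n^{c(g)}\,t^{1/p^n}.$$

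The group $\mu_{p^n}$ acts on $H^1(\bar U_n,V)$. For $n\ge1$ the *new part* $H^1(\bar U_n,V)^{\rm new}$ is the canonical complement of the $\mu_p$-invariants $H^1(\bar U_{n-1},V)$.

**Definition 0.1.1.**
(i) For a representation $W$ of an open subgroup of $G$, we let $\mathrm{Tate}(W)$ be the space of vectors with open stabilizer.

(ii) A local system $V$ on $U$ is *non-Kummer* if every Jordan–Hölder constituent of $V_{|\bar\pi}$ has nontrivial inertia action at some point of $\bar k^\times$.

The functor $\mathrm{Tate}$ is left exact and does not change when $k$ is enlarged. Condition (ii) is preserved by extension of the coefficient field and by pullback along $t\mapsto t^d$. Indeed, in both cases an irreducible constituent decomposes into a direct sum of mutually conjugate ones.

## 0.2 De Rham local systems

Let $Y$ be a smooth connected curve over $k$. We use the following results.

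**(D1)** A local system on $Y$ is de Rham in the sense of [Scho] as soon as its stalk at one closed point is de Rham (cf. [Li-Zh], Thm. 3.9).

**(D2)** There is a tensor functor $D$ from de Rham local systems to filtered algebraic vector bundles with regular connection satisfying Griffiths transversality. It is strictly exact and commutes with pullback, and all exponents of $D(\mathbb L)$ are rational. Moreover, $H^i(\bar Y,\mathbb L)$ is a de Rham representation of the same dimension as $H^i_{\rm dR}(Y,D(\mathbb L))$ (cf. [DLLZ], Thm. 1.1 and the logarithmic correspondence underlying it).

**(D3)** Cohomology of a de Rham local system with partial compact support is de Rham (cf. [LLZ]). This applies in particular to the relative group $H^1(\bar Y,x;\mathbb L)$ for $x\in Y(k)$.

**Lemma 0.2.1.** *Let $\mathbb L$ be de Rham on $U$ with $H^0(\bar\pi,\mathbb L)=0$. Each $m\in H^1(\bar\pi,\mathbb L)^G$ comes from an extension $0\to\mathbb L\to\mathbb E\to\mathbb Q_p\to0$ on $U$, unique up to unique isomorphism, and $\mathbb E$ is de Rham.*

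*Proof.* The first claim follows from the Hochschild–Serre spectral sequence. For the second take $x\in U(k)$ as base point. Sending $v\in\mathbb E_x$ to the cocycle $g\mapsto gv-v$ and to its image in $\mathbb Q_p$ defines a $G$-equivariant injection
$$\mathbb E_x\hookrightarrow Z^1(\bar\pi,\mathbb L_x)\oplus\mathbb Q_p=H^1(\bar U,x;\mathbb L)\oplus\mathbb Q_p.$$
Now apply (D3) and (D1). ∎

For a differential module $\mathcal W$ over $\bar k(t)$ we let $\mathrm{Sing}(\mathcal W)$ be the set of $x\in\bar k^\times$ for which $\mathcal W\otimes\bar k((t-x))$ is nontrivial.

**Lemma 0.2.2.** *Let $V$ be de Rham, non-Kummer and geometrically semisimple, and set $\mathcal V:=D(V)$. Then the connection $\mathcal V_{\bar k}$ is semisimple, and $\mathrm{Sing}(\mathcal W)\neq\emptyset$ for each of its constituents $\mathcal W$.*

*Proof.* We enlarge $k$ as needed. Let $\mathcal W\subseteq\mathcal V$ be a subconnection of rank $r$. Its determinant is a regular connection of rank one with rational exponents on an open subset of $\mathbb P^1$. Hence it becomes trivial on a finite étale Galois covering $U'$ of $U$.

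On $U'$ write $\bigwedge^rV=V_0\oplus V_1$, where $V_0$ is geometrically constant and $V_1$ has no geometric invariants. Then $D(V_0)$ is trivial and, by (D2), $D(V_1)$ has no horizontal section. Thus $\bigwedge^r\mathcal W$ lies in $D(V_0)$ and is a direct summand of $\bigwedge^r\mathcal V$ on $U'$. Averaging gives a horizontal retraction $\beta:\bigwedge^r\mathcal V\to\bigwedge^r\mathcal W$ on $U$. The map
$$\mathcal V\to\underline{\mathrm{Hom}}\big(\textstyle\bigwedge^{r-1}\mathcal W,\bigwedge^r\mathcal W\big)=\mathcal W,\qquad v\mapsto\beta(v\wedge-),$$
is then a horizontal retraction onto $\mathcal W$. This shows semisimplicity.

An irreducible summand with empty singular set extends to a regular connection on $\mathbb G_m$. It therefore has rank one and becomes trivial under some $t\mapsto t^d$. By (D2) the corresponding pullback of $V$ would have geometric invariants, which is excluded. ∎

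## 0.3 Period rings

For a perfectoid field $L\supseteq C$ set $A(L):=W(\mathcal O_{L^\flat})\otimes_{W(\mathbb F_q)}\mathcal O_k$. For $\rho\in p^{\mathbb Q}$ with $|\varpi|\le\rho<1$ let $B_\rho(L)$ be the ring $B_{[|\varpi|,\rho]}$ of [Fa-Fo]. It is the completion of $A(L)[1/p,1/[p^\flat]]$ for the norms
$$\sum[x_n]\varpi^n\mapsto\sup_n|x_n|\,r^n,\qquad|\varpi|\le r\le\rho.$$
Put $B(L):=\varprojlim_\rho B_\rho(L)$ and $\tau:=\log[\epsilon]$. We need the following facts (cf. ibid., Ch. 1, Ch. 2 and 7.1).

**(P1)** The $q$-Frobenius induces a $k$-linear endomorphism $\varphi$ of $B(L)$. There are natural maps $k\otimes_{k_0}B^+_{\rm cris}(L)\to B(L)$ and $\iota:B_\rho(L)\to B^+_{\rm dR}(L)$, the first compatible with $\varphi$.

**(P2)** The maps $\iota$ and $\varphi$ are injective on $B(C)$.

**(P3)** If $L'$ is the completed algebraic closure of $L$ and $G_L$ the absolute Galois group of $L$, then
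$$H^0(G_L,B_\rho(L'))=B_\rho(L),\qquad H^1(G_L,B_\rho(L'))=0.$$
By the Ax–Sen–Tate theorem and dévissage one also has $(B_{\rm dR}(L')/\mathrm{Fil}^n)^{G_L}=B_{\rm dR}(L)/\mathrm{Fil}^n$.

Finally we set $B_{\log}(L):=B(L)[1/\tau][u]$ with a variable $u$. We extend $\varphi$ and $\iota$ by $\varphi(u)=qu$ and $\iota(u)=\log([p^\flat]/p)$. Then $k\otimes_{k_0}B_{\rm st}(L)$ maps to $B_{\log}(L)$, compatibly with $\varphi$ and $\partial_u$. We have $\partial_u\varphi=q\varphi\partial_u$, and $\varphi$ is injective on $B_{\log}(C)$.

# Chapter 1. The Mellin module

***Throughout this chapter $V$ is a non-Kummer de Rham local system on $U$.***

## 1.1 The definition of the Mellin module

Let $\Lambda:=\mathbb Z_p[[X-1]]$, let $R:=\Lambda[1/p]$, which is a principal ideal domain, and let $F$ be its fraction field. The group $G$ acts by $\sigma(X)=X^{\nu(\sigma)}$. We let $g\in\pi$, with image $\sigma\in G$, act on $R$ by
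$$g\cdot f:=X^{c(g)}\sigma(f).\tag{1.1.1}$$

**Definition 1.1.1.** The *Mellin module* of $V$ is $M:=H^1(\bar\pi,V\otimes R)$ with its semilinear $G$-action.

If $\bar\pi$ is free on $b$ generators, then $M$ is the cokernel of the coboundary map $V\otimes R\to(V\otimes R)^b$. So its formation commutes with passage to quotients of $R$. As $V$ is non-Kummer, the coboundary map is injective modulo every maximal ideal of $R$. Hence $M$ is free of finite rank.

Let $\Phi_n(X)$ be the $p^n$-th cyclotomic polynomial. By Shapiro's lemma
$$M/\Phi_nM\simeq H^1(\bar U_n,V)^{\rm new}.\tag{1.1.2}$$
The completion of $R$ at $X=1$ is $\mathbb Q_p[[z]]$ with $z:=\log X$. With the action (1.1.1) it is the logarithm sheaf of $\mathbb G_m$. We put $\widehat M:=M\otimes_R\mathbb Q_p[[z]]$.

## 1.2 The interpolation result

Tate vectors on infinitely many levels need not be compatible with each other. We show that they nevertheless leave a trace in $M$. Let $H\subseteq G$ be the kernel of $\nu$, which acts $R$-linearly on $M$, and put $\Gamma:=G/H$.

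**Proposition 1.2.1.** *Assume that $\mathrm{Tate}(M/\Phi_nM)\ne0$ for infinitely many $n$. After enlarging $k$ there are a nonzero $G$-stable saturated submodule $M_0\subseteq M$ and a continuous cocycle $\kappa:G\to\mathbb Z_p(1)=\mathbb Z_p$ such that every $h\in H$ acts on $M_0$ as multiplication by $X^{\kappa(h)}$.*

We need a special case of Monsky's results on torsion points of formal tori (cf. [Mon]). A direct proof is given in 1.4.

**Lemma 1.2.2.** *For each $d$ there is an integer $N\ge1$ with the following property. Let $P(X,Y)\in\Lambda[Y]$ be monic and irreducible of degree at most $d$. Assume that for infinitely many $n$ the polynomial $P(\epsilon_n,Y)$ vanishes at a root of unity. Then each root $\psi\in\bar F$ of $P$ satisfies $\psi^N\in X^{\mathbb Z_p}$.*

*Proof of Prop. 1.2.1.*

*Step 1: (A common eigenvector)*

The space $\mathcal T_n:=\mathrm{Tate}(M/\Phi_nM)$ is a vector space over the field $R/\Phi_n$, and $H$ acts on it through a finite group. By Jordan's theorem there is an $e\geq1$, independent of $n$, such that $g^e$ and $h^e$ commute on $\mathcal T_n$ for all $g,h\in H$.

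Choose a non-principal ultrafilter on the set of $n$ with $\mathcal T_n\neq0$, and let $\Omega$ be the ultraproduct of the fields $R/\Phi_n$. It contains $F$, because a nonzero element of $R$ has only finitely many prime factors. The ultraproduct of the $\mathcal T_n$ is a nonzero $H$-stable subspace $\mathcal T\subseteq M\otimes_R\Omega$.

Let $\mathbf G$ be the Zariski closure of the image of $H$ in $\mathrm{GL}(M\otimes_RF)$. It preserves $\mathcal T$, and its $e$-th powers commute on $\mathcal T$. The $e$-th powers are dense in the identity component $\mathbf G^0$, so $\mathbf G^0$ acts commutatively on $\mathcal T$. Hence it has an eigenvector in $\mathcal T\otimes\bar\Omega$. Let $H'\subseteq H$ be the preimage of $\mathbf G^0$, a subgroup of finite index, and let $\psi:H'\to\bar F^\times$ be the eigencharacter.

*Step 2: (The shape of the character)*

For $h\in H'$ let $P$ be the minimal polynomial of $\psi(h)$ over $F$. It lies in $\Lambda[Y]$, since $h$ preserves a finitely generated $\Lambda$-lattice and $\Lambda$ is normal. The endomorphism $P(h)$ is singular on $\mathcal T$, hence on infinitely many $\mathcal T_n$. The eigenvalues of $h$ on $\mathcal T_n$ are roots of unity. So Lemma 1.2.2 gives $\psi(h)^N\in X^{\mathbb Z_p}$ with $N$ independent of $h$.

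Consequently $\psi$ takes values in $X^{\mathbb Z_p}$ on a subgroup of finite index. The eigenspace of this subgroup is defined over $F$, so it contains a vector $v\in M\setminus\{0\}$. The subgroup $\{h\in H:hv\in X^{\mathbb Z_p}v\}$ is closed and of finite index, hence open. After enlarging $k$ it equals $H$, and $hv=X^{\kappa(h)}v$ for a continuous homomorphism $\kappa:H\to\mathbb Z_p$.

*Step 3: (Conclusion of the proof)*

Let $M_0\subseteq M$ be the eigenspace of $H$ for $X^\kappa$; it is saturated. The group $G$ permutes the finitely many eigenspaces of $H$. Enlarging $k$ while keeping $M_0$, we may assume that $M_0$ is $G$-stable and $\Gamma\simeq\mathbb Z_p$. Then $\kappa(\sigma h\sigma^{-1})=\nu(\sigma)\kappa(h)$. Since $H^2(\Gamma,\mathbb Z_p(1))=0$, the homomorphism $\kappa$ extends to a cocycle on $G$. ∎

## 1.3 The convergent eigenvectors

An element of $\widehat M$ is called *convergent* if its coordinates in an $R$-basis of $M$ are power series in $z$ with positive radius of convergence.

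**Proposition 1.3.1.** *Let $M_0$ and $\kappa$ be as in Prop. 1.2.1. After enlarging $k$, the module $M_0\otimes_R\mathbb Q_p[[z]]$ has a basis consisting of convergent elements $m$, each of which satisfies*
$$\sigma m=\nu(\sigma)^wX^{\kappa(\sigma)}m\quad\text{for all }\sigma\in G\tag{1.3.1}$$
*with some $w=w(m)\in\mathbb Z$.*

*Proof.* Let $\mathrm{Log}^\kappa_n$ be $\mathbb Q_p[z]/z^n$ with the action (1.1.1), where $c$ is replaced by $c-\kappa$. Its stalks are symmetric powers of extensions of $\mathbb Q_p$ by $\mathbb Q_p(1)$, so it is de Rham. For the twisted action $\sigma*m:=X^{-\kappa(\sigma)}\sigma m$ we have
$$\widehat M/z^n=H^1(\bar\pi,V\otimes\mathrm{Log}^\kappa_n).$$
By (D2) the subrepresentation $M_0/(X-1)^n$ is Hodge–Tate. It factors through $\Gamma$, so by Sen's theory an open subgroup of $\Gamma$ acts on it by a direct sum of integral powers of $\nu$.

Enlarge $k$ such that for $n=1$ this subgroup is $\Gamma$. Let $\gamma_0$ be a generator of $\Gamma$ and $\nu_0:=\nu(\gamma_0)$; we may assume $\nu_0\equiv1\bmod p^2$. As $\gamma_0$ acts semisimply for every $n$, an eigenbasis modulo $z$ lifts to an eigenbasis of $M_0\otimes_R\mathbb Q_p[[z]]$. Its members satisfy (1.3.1).

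For the convergence choose an $R$-basis of $M_0$ in which $\gamma_0$ has a matrix $\sum A_iz^i$ with $A_0=\mathrm{diag}(\nu_0^{w_1},\dots,\nu_0^{w_r})$. This series has positive radius of convergence. The coordinate vector $\sum f_nz^n$ of an eigenvector satisfies
$$(\nu_0^nA_0-\nu_0^w)f_n=-\sum_{i\ge1}\nu_0^{n-i}A_if_{n-i}.$$
For large $n$ the inverse of the matrix on the left has norm at most $|\log\nu_0|^{-1}\prod_l|n+w_l-w|^{-1}$. Since $|n!|^{-1}$ grows at most exponentially, so does $\|f_n\|$. ∎

## 1.4 Proof of Lemma 1.2.2

Let $P(\epsilon_n,\eta_n)=0$ with roots of unity $\eta_n$. As $\eta_n$ has degree at most $d$ over $\mathbb Q_p(\epsilon_n)$, there is an $N_0$, depending only on $p$ and $d$, such that $\eta_n^{N_0}=\epsilon_n^{s_n}$ with $s_n\in\mathbb Z_p$. We choose $N_0$ so that it also kills all roots of unity of degree at most $d$ over $\mathbb Q_p$.

Pass to a subsequence with $s_n\to s$, and let $Q(X,Y)\in\Lambda[Y]$ be the minimal polynomial of $\psi^{N_0}X^{-s}$. Then $Q(\epsilon_n,\xi_n)=0$, where $\xi_n:=\epsilon_n^{s_n-s}$ has order $p^{a_n}$ and $n-a_n\to\infty$.

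Suppose that $a_n\to\infty$. Write $Q(X,1+W)=\sum_iQ_i(X)W^i$ and $e_n:=(p-1)p^{n-1}$. If $Q_i\neq0$ has Iwasawa invariants $\mu_i,\lambda_i$, then for large $n$
$$v_p\big(Q_i(\epsilon_n)(\xi_n-1)^i\big)=\mu_i+\frac{\lambda_i}{e_n}+\frac{i}{e_{a_n}}.$$
For large $n$ these numbers are pairwise distinct, because $e_{a_n}\to\infty$ and $e_n/e_{a_n}\to\infty$. So the sum of the terms cannot vanish, a contradiction.

Hence $\xi_n=\xi$ is constant along a subsequence. Then $Q(X,\xi)$ has infinitely many zeros and vanishes identically. Thus $\psi^{N_0}X^{-s}$ is a root of unity of degree at most $d$ over $\mathbb Q_p$, and $N:=N_0^2$ has the required property. ∎

# Chapter 2. The residues and the reciprocity law

***In this chapter $V$ is non-Kummer, de Rham and geometrically semisimple. We assume in addition that $\mathcal V:=D(V)$ satisfies:***

**(N)** For some $r_0>1$ the punctured disc $0<|t|<r_0$ lies in $U^{\rm an}$. On it $\mathcal V$ has a basis, meromorphic at $0$, in which the matrix of $\nabla_\theta$ is constant and nilpotent.

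We will see in 3.1 that (N) can always be arranged.

## 2.1 The horizontal periods

We restrict $V$ to a field attached to the circle $|t|=1$. There the local solutions of $\mathcal V$ acquire a Frobenius.

Let $\mathcal K$ be the fraction field of the $\varpi$-adic completion of $\mathcal O_k((t))$. It is a complete discretely valued field with residue field $E:=\mathbb F_q((t))$. We take an algebraic closure $\bar{\mathcal K}$ as base point of $U$ and write $\mathcal C$ for its completion. With $\ell:=\log([t^\flat]/t)$, the de Rham period ring of $\mathcal K$ (cf. [Br]) is
$$\mathcal OB_{\rm dR}=B^+_{\rm dR}(\mathcal C)[[\ell]][1/\tau].$$
It is a $\mathcal K$-algebra whose $G_{\mathcal K}$-invariants are $\mathcal K$. It is filtered by giving $\tau$ and $\ell$ degree one. We have $g\ell=\ell+c(g)\tau$, and $\theta$ extends to it as $-\partial/\partial\ell$. In particular
$$\theta x\in\mathrm{Fil}^{n-1}\ \Longrightarrow\ x\in B_{\rm dR}(\mathcal C)+\mathrm{Fil}^n.\tag{2.1.1}$$
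For a de Rham local system $\mathbb L$ on $U$, the isomorphism defining $D(\mathbb L)$ pulls back along $k\langle t^{\pm1}\rangle\to\mathcal K$ to a horizontal, filtered and $G_{\mathcal K}$-equivariant isomorphism
$$\mathbb L\otimes_{\mathbb Q_p}\mathcal OB_{\rm dR}\simeq D(\mathbb L)(U)\otimes_{\mathcal O(U)}\mathcal OB_{\rm dR}.\tag{2.1.2}$$

**Definition 2.1.1.** We set $\mathcal S:=\mathrm{Hom}_{G_{\mathcal K}}(V,B_{\rm dR}(\mathcal C))$.

By (2.1.2) this is the $k$-vector space of horizontal linear forms $\mathcal V(U)\to\mathcal K$.

**Lemma 2.1.2.** *For $\lambda\in\mathcal S$ and $\omega\in\mathcal V(U)$ the element $\lambda(\omega)$ lies in $k((t))$ and converges for $0<|t|<r_0$. If $\lambda(\omega)=0$ for all $\lambda$, then $\omega=0$.*

*Proof.* Comparing coefficients shows that a horizontal form with values in $\mathcal K$ or in $k((t))$ is constant in the basis of (N). This gives the first claim. The common kernel of all $\lambda$ is a subconnection, hence a direct summand by Lemma 0.2.2. It is unipotent over $k((t))$ and has no nonzero horizontal form with values in $k((t))$. Therefore it is zero. ∎

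The next argument is the one used for horizontal de Rham representations by Ohkubo [Oh].

**Proposition 2.1.3.** *After enlarging $k$, every $\lambda\in\mathcal S$ takes values in the subring $k\otimes_{k_0}B_{\rm st}(\mathcal C)$ of $B_{\rm dR}(\mathcal C)$. This remains true under further enlargement.*

*Proof.* Every de Rham representation of $G_{\mathcal K}$ becomes semistable over a finite extension $\mathcal K'$ (cf. [Mor], [Oh]). By Epp's theorem [Ep] we may enlarge $k$, and $\mathcal K'$ with it, until $\varpi$ is a uniformizer of $\mathcal K'$. Then $\mathcal K'=k\otimes_{k_0}\mathcal K'_0$, where $\mathcal K_0'$ is the fraction field of a Cohen ring. Over $\mathcal K'$ we thus have
$$D_{\rm dR}(V^\vee)=\mathcal K'\otimes_{\mathcal K_0'}D_{\rm st}(V^\vee)=k\otimes_{k_0}D_{\rm st}(V^\vee),$$
compatibly with the connections. Taking horizontal elements gives
$$\mathrm{Hom}_{G_{\mathcal K'}}(V,B_{\rm dR}(\mathcal C))=k\otimes_{k_0}\mathrm{Hom}_{G_{\mathcal K'}}(V,B_{\rm st}(\mathcal C)),$$
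and the left side contains $\mathcal S$. The last claim holds because $\mathcal S$ commutes with finite extension of $k$. ∎

We assume from now on that $k$ is large enough for this proposition. Composition with $\varphi$ and $\partial_u$ then defines $k$-linear endomorphisms of $\mathcal S$. The first is injective, hence bijective, and the second is nilpotent. We fix $h\geq0$ such that all $\lambda\in\mathcal S$ take values in $\tau^{-h}B(\mathcal C)[u]$.

## 2.2 The construction of the residues

Let $\bar G:=\mathrm{Gal}(\bar{\mathcal K}/\mathcal K\bar k)$, which maps to $\bar\pi$. Let $\widetilde{\mathcal K}$ be the completion of $\mathcal K\bar k(t^{1/p^\infty})$ and $\widetilde G\subseteq\bar G$ its absolute Galois group. The cocycle $c$ identifies $\bar G/\widetilde G$ with $\mathbb Z_p$; let $\gamma$ be the generator with $c(\gamma)=1$. We have
$$\mathcal O_{\widetilde{\mathcal K}}/\varpi=(\mathcal O_C/\varpi)\otimes_{\mathbb F_q}E^{\rm perf},\tag{2.2.1}$$
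so $\widetilde{\mathcal K}$ is perfectoid.

**Lemma 2.2.1.** *There is an $A(C)$-linear map $\mathrm{ct}:A(\widetilde{\mathcal K})\to A(C)$ with*
$$\mathrm{ct}(1)=1,\qquad\mathrm{ct}\circ\varphi=\varphi\circ\mathrm{ct},\qquad\mathrm{ct}\circ\gamma=\mathrm{ct}.$$

*Proof.* The map $E^{\rm perf}\to\mathcal O_{\widetilde{\mathcal K}}/\varpi$ lifts uniquely to $\mathcal O_{\widetilde{\mathcal K}^\flat}$, with $t\mapsto t^\flat$. By (2.2.1) the ring $A(\widetilde{\mathcal K})$ is the $(\varpi,[\varpi^\flat])$-adic completion of
$$A(C)\otimes_{\mathcal O_k}\bigcup_n\mathcal O_k((T^{1/p^n})),\qquad T=[t^\flat],\quad\varphi(T)=T^q.$$
Define $\mathrm{ct}$ by taking the coefficient of $T^0$. Only the invariance under $\gamma$ needs an argument.

For $f\in\mathcal O_k((T^{1/p^n}))$ and $N\ge1$ write
$$f=\sum_{i\in p^{-n}\mathbb Z,\ 0\le i<q^N}T^i\varphi^N(f_i),\qquad f_i\in\mathcal O_k((T)).$$
The ramified Witt coordinates of $f_i$ lie in $E$, and $\gamma$ fixes the image of $E$ modulo $\varpi^\flat$. Hence the Witt coordinates of $(\gamma-1)\varphi^N(f_i)$ are divisible by $(\varpi^\flat)^{q^N}$, and these elements tend to zero uniformly in $i$ as $N\to\infty$. So $\mathrm{ct}(\gamma f)$ is the limit of
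$$\sum_i[\epsilon^i]\,\mathrm{ct}(T^i\varphi^N(f_i)).$$
Only $i=0$ contributes to this sum, which therefore equals $\mathrm{ct}(f)$. ∎

Being $A(C)$-linear, $\mathrm{ct}$ extends to $B_\rho(\widetilde{\mathcal K})$ and to $B_{\rm dR}(\widetilde{\mathcal K})$, compatibly with $\iota$ and the filtration. By (P3) we obtain a map
$$\mathrm{res}:H^1(\bar G,B_\rho(\mathcal C))=B_\rho(\widetilde{\mathcal K})/(\gamma-1)\xrightarrow{\ \mathrm{ct}\ }B_\rho(C),$$
where the identification evaluates a cocycle of $\bar G/\widetilde G$ at $\gamma$.

For $j\in\mathbb Z$ and $\lambda\in\mathcal S$ consider the continuous map
$$\Psi_j^\lambda:V\otimes R\to\tau^{-h}B(\mathcal C)[u],\qquad v\otimes f(X)\mapsto\lambda(v)\,f([\epsilon]^j)\,[t^\flat]^j.$$
It is $\bar G$-equivariant because $g[t^\flat]=[\epsilon]^{c(g)}[t^\flat]$. Its values have bounded degree in $u$, and $\bar G$ fixes $u$ and $\tau$.

**Definition 2.2.2.** The *$j$-th residue along $\lambda$* is the map
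$$r_j^\lambda:M\to\tau^{-h}B(C)[u]\subseteq B_{\log}(C)$$
obtained by restricting a class to $\bar G$, applying $\Psi_j^\lambda$, and taking $\mathrm{res}$ coefficientwise for every $\rho$.

It is $k$-linear in $\lambda$. Since $\varphi\circ\Psi_j^\lambda=\Psi_{qj}^{\varphi\lambda}$, we have for $f\in R$ and $m\in M$:
$$r_j^\lambda(fm)=f([\epsilon]^j)\,r_j^\lambda(m),\qquad\varphi\, r_j^\lambda(m)=r_{qj}^{\varphi\lambda}(m),\qquad\partial_u\,r_j^\lambda(m)=r_j^{\partial_u\lambda}(m).\tag{2.2.2}$$

**Remark 2.2.3.** The residues extend beyond $M$ in two ways.

(i) For every $j$ the substitution $z\mapsto j\tau$ extends $\iota r_j^\lambda$ to a map $\widehat M\to B_{\rm dR}(C)$. It sends $z^n\widehat M$ into $\mathrm{Fil}^{n-h}$.

(ii) A power series $f(z)$ with positive radius of convergence converges at $j\tau$ in $B^+_{\rm cris}(C)$ once $j$ is divisible by a high power of $p$. For convergent $m$ and such $j$ we thus get $r_j^\lambda(m)\in B_{\log}(C)$. This is compatible with (i), and (2.2.2) continues to hold.

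## 2.3 The reciprocity law

We now compute all residues of a Galois eigenvector. The de Rham realization of the logarithm sheaf is the connection $\mathrm d+a\,\mathrm dt/t$ with a formal parameter $a$. The Hodge filtration forces the class of an eigenvector to be a polynomial in $a$, so it can be evaluated at the integers $a=j$.

Let $\kappa:G\to\mathbb Z_p(1)$ be a continuous cocycle. Since $H^1(G,\mathrm{Fil}^1B_{\rm dR}(C))=0$, there is an $\ell_\kappa\in\mathrm{Fil}^1B_{\rm dR}(C)$ with $\sigma\ell_\kappa=\ell_\kappa+\kappa(\sigma)\tau$. We write $[t^i]y$ for the $i$-th coefficient of a Laurent series $y$.

**Theorem 2.3.1.** *Let $m\in\widehat M$ be nonzero and satisfy (1.3.1). There is a nonzero section $\omega\in\mathcal V(U)$ such that for all $j\in\mathbb Z$ and $\lambda\in\mathcal S$*
$$\iota r_j^\lambda(m)=\tau^{w+1}\exp(j\ell_\kappa)\cdot[t^{-j}]\,\lambda(\omega).\tag{2.3.1}$$

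*Proof.*

*Step 1: (The logarithm sheaf)*

In $\mathrm{Log}^\kappa_n\otimes\mathcal OB_{\rm dR}$ put
$$a:=z/\tau,\qquad e:=\exp(-a(\ell-\ell_\kappa)).$$
The element $e$ is $G_{\mathcal K}$-invariant, lies in $\mathrm{Fil}^0$ and satisfies $\theta e=ae$. As $\mathrm{Log}_n^\kappa$ has graded pieces $\mathbb Q_p(i)$ with $i\ge0$, the section $1$ of $D(\mathbb Q_p)$ has a unique lift to $\mathrm{Fil}^0D(\mathrm{Log}^\kappa_n)$. Under (2.1.2) this lift must be $e$. By functoriality the $a^ie$, $0\le i<n$, then form an algebraic basis of $D(\mathrm{Log}^\kappa_n)$. It splits the filtration, with $a^ie$ in degree $-i$.

*Step 2: (Construction of $\omega$)*

Let $\mathbb L_n:=V(-w)\otimes\mathrm{Log}_n^\kappa$, where we use $\epsilon$ to identify $V(-w)$ with $V$ as a $\bar\pi$-module. It has no geometric invariants, and $m$ defines a class in $H^1(\bar\pi,\mathbb L_n)^G$. Lemma 0.2.1 gives a compatible system of de Rham extensions
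$$0\to\mathbb L_n\to\mathbb E_n\to\mathbb Q_p\to0.$$
As $U$ is affine and $D$ is strictly exact, we can choose compatible lifts $x_n\in\mathrm{Fil}^0D(\mathbb E_n)(U)$ of $1$. By Griffiths transversality
$$\nabla_\theta x_n=\sum_{i<n}\omega_i\,a^i\tau^we,\qquad\omega_i\in\mathrm{Fil}^{i-w-1}\mathcal V(U),$$
with $\omega_i$ independent of $n$. The filtration of $\mathcal V$ is finite, so $\omega_i=0$ for large $i$. We define
$$\omega:=\sum_i(-\nabla_\theta)^i\omega_i.$$

In $\mathcal V(U)[a]$ we have $\sum\omega_ia^i\equiv\omega$ modulo the image of $\nabla_\theta+a$. If $\omega$ were zero, each $x_n$ could therefore be modified to a horizontal lift of $1$. By (D2) every $\mathbb E_n$ would have a nonzero geometric invariant and hence would split over $\bar\pi$. This would give $m=0$. So $\omega\neq0$.

*Step 3: (A primitive of the cocycle)*

Fix $j$, $\lambda$ and $n$, and choose $m'\in M$ with $m'\equiv m\bmod z^n$. Represent $m'$ by a cocycle, also written $m'$. There is a lift $y_n\in\mathbb E_n$ of $1$ with $m'(g)\equiv gy_n-y_n\bmod z^n$ for $g\in\bar\pi$. The element $y_n-x_n$ lies in $\mathbb L_n\otimes\mathrm{Fil}^0\mathcal OB_{\rm dR}$, and $x_n$ is Galois invariant.

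Extend $\Psi_j^\lambda$ linearly over $\mathcal OB_{\rm dR}$, with $z\mapsto j\tau$. It sends $y_n-x_n$ to an element $\Xi\in\mathcal OB_{\rm dR}/\mathrm{Fil}^{n-h}$ with
$$\Psi_j^\lambda(m'(g))\equiv(g-1)\Xi\qquad(g\in\bar G).$$
The substitution turns $a$ into $j$ and $[t^\flat]^je$ into $t^j\exp(j\ell_\kappa)$. Hence
$$\theta\,\Xi\equiv-\tau^w\exp(j\ell_\kappa)\,f\pmod{\mathrm{Fil}^{n-h-1}},\qquad f:=t^j\sum_ij^i\lambda(\omega_i).$$
By Lemma 2.1.2 the series $f$ converges beyond the unit circle. So we can write $f=f_0+\theta f_1$ with $f_0\in k$ and $f_1\in\mathcal K$. Since $\lambda$ is horizontal,
$$f_0=\sum_ij^i\,[t^{-j}]\lambda(\omega_i)=[t^{-j}]\lambda(\omega).$$
Now (2.1.1) yields $\Xi\equiv\tau^w\exp(j\ell_\kappa)(f_0\ell-f_1)+b$ with $b\in B_{\rm dR}(\mathcal C)$. Therefore
$$\Psi_j^\lambda(m'(g))\equiv\tau^{w+1}\exp(j\ell_\kappa)\,f_0\,c(g)+(g-1)b\pmod{\mathrm{Fil}^{n-h}}.\tag{2.3.2}$$

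*Step 4: (Computation of the residue)*

By (P3) the cocycle $\Psi_j^\lambda\circ m'$ is cohomologous to a cocycle $\xi$ of $\bar G/\widetilde G$ with values in $\tau^{-h}B_\rho(\widetilde{\mathcal K})[u]$. By definition $\iota r_j^\lambda(m')=\mathrm{ct}(\iota\xi(\gamma))$.

After changing $b$, congruence (2.3.2) holds with $\iota\xi(g)$ on the left. Taking $g\in\widetilde G$ and using (P3) shows that $b$ lies in $B_{\rm dR}(\widetilde{\mathcal K})$ modulo $\mathrm{Fil}^{n-h}$. Now take $g=\gamma$ and apply $\mathrm{ct}$, which kills $(\gamma-1)b$. This gives (2.3.1) modulo $\mathrm{Fil}^{n-h}$. As $n$ was arbitrary, the theorem follows. ∎

**Remark 2.3.2.** The Kummer sheaf $V=\mathbb Q_p(1)$ illustrates the mechanism. The norm compatible units $1-t^{1/p^n}$ lead to the series $\sum_{i\geq1}t^i$, whose coefficients are invariant under $i\mapsto qi$. We now show that a symmetry of this kind is impossible for non-Kummer $V$.

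# Chapter 3. The main result and its applications

## 3.1 The main result

**Theorem 3.1.1.** *Let $V$ be a non-Kummer de Rham local system on $U$. Then*
$$\mathrm{Tate}\big(H^1(\bar U_n,V)^{\rm new}\big)=0$$
*for all but finitely many $n$.*

*Proof.*

*Step 1: (Reduction to the situation of Chapter 2)*

The socle filtration of $V_{|\bar\pi}$ is $\pi$-stable. Its graded pieces are de Rham and non-Kummer, and they have no cohomology on $\bar U_n$ outside degree one. As $\mathrm{Tate}$ is left exact, we may assume that $V$ is geometrically semisimple.

Next, let $U'\to U$ be the covering $t=t'^{\,d}$, where $d=d'p^e$ with $p\nmid d'$. Pullback along $U'_n\to U_{n+e}$, $s=s'^{\,d'}$, embeds $H^1(\bar U_{n+e},V)^{\rm new}$ into $H^1(\bar U'_n,V)^{\rm new}$ for $n\geq1$. So we may pass to $U'$. By (D2) we can thus assume that $\mathcal V$ has a logarithmic extension at $0$ with nilpotent residue.

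The formal gauge transformation to a constant matrix has positive $p$-adic radius of convergence. Indeed, its $n$-th coefficient is found by inverting $n$ plus a fixed nilpotent operator, so the estimate in the proof of Prop. 1.3.1 applies. Replacing the coordinate $t$ by $t/p^N$ with $N$ large now gives (N). This changes each $U_n$ only by a twist which is trivial over a finite extension of $k$.

Suppose that the theorem fails. After enlarging $k$ we have Prop. 2.1.3, the data $M_0,\kappa$ of Prop. 1.2.1, and a basis of convergent eigenvectors as in Prop. 1.3.1. Below, $\mu$ is always so large that Rem. 2.2.3 (ii) applies for $j\in p^\mu\mathbb Z$, both to this basis and to the inverse change of basis.

*Step 2: (Some residue does not vanish)*

For a member $m$ of the basis put
$$\mathcal S_\mu(m):=\{\lambda\in\mathcal S: r_j^\lambda(m)=0\text{ for all }j\in p^\mu\mathbb Z\}.$$
These subspaces increase with $\mu$, so they are eventually equal to a subspace $\mathcal S'(m)$. We fix $\mu$ so large that this has happened for all members of the basis.

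Assume that $\mathcal S'(m)=\mathcal S$ for all of them. Then $r_j^\lambda(M_0)=0$ for all $\lambda$ and all $j\in p^\mu\mathbb Z$. By (2.2.2) we have $\varphi^\mu r_j^\lambda=r^{\varphi^\mu\lambda}_{q^\mu j}$ on $M_0$, and $\varphi$ is injective. Hence $r_j^\lambda(M_0)=0$ for all $j\in\mathbb Z$. For any member of the basis, Thm. 2.3.1 now gives a section $\omega\ne0$ killed by every $\lambda$. This contradicts Lemma 2.1.2.

So we may fix $m$ with $\mathcal S':=\mathcal S'(m)\neq\mathcal S$. By (2.2.2) the space $\mathcal S'$ is stable under $\varphi$ and $\partial_u$. Therefore
$$\mathcal S'':=\{\lambda\in\mathcal S:\partial_u\lambda\in\mathcal S'\}$$
is stable under $\varphi$. It strictly contains $\mathcal S'$, because $\partial_u$ is nilpotent.

For $\lambda\in\mathcal S''$ and $j\in p^\mu\mathbb Z$ the residue $r_j^\lambda(m)$ does not involve $u$. It thus lies in the field $\mathbf F:=\mathrm{Frac}\,B(C)$. By (P2) we regard $\mathbf F$ as a subfield of $B_{\rm dR}(C)$, and $\varphi$ extends to $\mathbf F$. At least one of these residues is nonzero.

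*Step 3: (The functional equation)*

Let $\omega$ and $w$ belong to $m$ as in Thm. 2.3.1, and put $b_i^\lambda:=[t^i]\lambda(\omega)\in k$. Consider the subgroup
$$J:=\{j\in p^\mu\mathbb Z:\exp(j\ell_\kappa)\in\mathbf F\}.$$
For $j\in J$ the quotient $\varphi(\exp(j\ell_\kappa))/\exp(qj\ell_\kappa)$ is $G$-invariant, hence lies in $k^\times$. It is multiplicative in $j$ and $J$ is cyclic, so it equals $\alpha^{-j}$ for some fixed $\alpha\in\bar k^\times$.

We claim that
$$b_{qi}^{\varphi\lambda}=q^{w+1}\alpha^i\,b_i^\lambda\qquad\text{for all }\lambda\in\mathcal S'',\ i\in p^\mu\mathbb Z.\tag{3.1.1}$$
Put $j:=-i$. If $b_i^\lambda=0$, then $r_j^\lambda(m)=0$ by (2.3.1), so $r_{qj}^{\varphi\lambda}(m)=0$ and both sides vanish. Otherwise (2.3.1) shows that $j\in J$. We then apply $\varphi$ to (2.3.1) and use (2.2.2) and $\varphi(\tau)=q\tau$. This proves the claim.

For a multiple $N$ of $p^\mu$ set
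$$y_N^\lambda(t):=\sum_{N\mid i}b_i^\lambda t^i=\frac1N\sum_{\zeta^N=1}\lambda(\omega)(\zeta t).\tag{3.1.2}$$
Then (3.1.1) reads
$$y_{qN}^{\varphi\lambda}(t)=q^{w+1}\,y_N^\lambda(\alpha t^q).\tag{3.1.3}$$

*Step 4: (Counting singular points)*

Let $\mathcal D_N\subseteq\bar k((t))$ be the differential module over $\bar k(t)$ generated by the $y_N^\lambda$ with $\lambda\in\mathcal S''$. By (3.1.2) it is a subquotient of a finite direct sum of pullbacks of $\mathcal V$ under rotations $t\mapsto\zeta t$. By Lemma 0.2.2 it is therefore semisimple. Each of its constituents has at least one and at most $s_0:=\#(\bar k^\times\setminus U(\bar k))$ singular points. Thus
$$1\le\#\mathrm{Sing}(\mathcal D_N)\le s_0\cdot\dim\mathcal D_N\qquad\text{if }\mathcal D_N\ne0.\tag{3.1.4}$$

We have $\mathcal D_{p^\mu}\neq0$ by Step 2. The map $\varphi$ is bijective on $\mathcal S''$, and $1,t,\dots,t^{q-1}$ are linearly independent over $\bar k((t^q))$. Hence (3.1.3) identifies $\mathcal D_{qN}$ with the pullback of $\mathcal D_N$ along $t\mapsto\alpha t^q$. This map is an étale covering of $\mathbb G_m$ of degree $q$.

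It follows that all modules $\mathcal D_{q^np^\mu}$ have the same dimension, while the $n$-th has at least $q^n$ singular points. For large $n$ this contradicts (3.1.4). ∎

## 3.2 Application to algebraic cycles

Let $B$ be a smooth connected affine curve over $\mathbb C$, let $t$ be a nonconstant unit on $B$, and let $f:\mathcal X\to B$ be smooth and projective. Write $B_n\to B$ for the covering $s^{p^n}=t$ and put $\mathcal X_n:=\mathcal X\times_BB_n$. By Deligne's semisimplicity theorem [De] there is a unique decomposition
$$R^{2r-1}f_*\mathbb Q(r)=\mathbb V_{\rm fin}\oplus\mathbb V_{\rm var},$$
where $\mathbb V_{\rm fin}$ is the largest sub-local system with finite monodromy. Let
$$\mathrm{Alg}_n^r\subseteq H^1(B_n,\mathbb V_{\rm var})$$
be the span of the projected classes of those cycles of codimension $r$ on $\mathcal X_n$ which are homologically trivial on the fibers.

**Theorem 3.2.1.** *For every prime $p$ and every $r$ there is an $n_0$ such that pullback gives $\mathrm{Alg}^r_{n_0}=\mathrm{Alg}^r_n$ for all $n\ge n_0$. If $\mathbb V_{\rm fin}=0$, the rank of the group of codimension $r$ cycles on $\mathcal X_n$ modulo homological equivalence is bounded independently of $n$.*

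*Proof.* All data are defined over a finitely generated field, and this field embeds into a finite extension $k$ of $\mathbb Q_p$. Extend the embedding to an isomorphism $\mathbb C\simeq\bar k$. Then $\mathbb V_{\rm var}\otimes\mathbb Q_p$ descends to a direct summand $W$ of $R^{2r-1}f_*\mathbb Q_p(r)$ over $k$, and $W$ is de Rham by (D1). Every cycle is defined over a finite extension of $k$, so $\mathrm{Alg}_n^r$ consists of Tate vectors.

Restriction to a dense open subset of a smooth curve is injective on $H^1$. To show that a class has no new components of high level we may therefore assume that $t:B\to U\subseteq\mathbb G_m$ is finite étale. With $V:=t_*W$ we then have $H^1(\bar B_n,W)=H^1(\bar U_n,V)$.

The identity component of the geometric monodromy group of $V$ is semisimple (cf. [De], 4.2) and has no invariants in $V$. So no constituent of $V$ has abelian monodromy, and $V$ is non-Kummer. By Thm. 3.1.1 there is an $n_0$ such that $\mathrm{Alg}^r_n$ is fixed by $\mu_{p^{n-n_0}}$ for all $n\ge n_0$. Pushing cycles forward to $\mathcal X_{n_0}$ gives the first claim.

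The second claim follows from the Leray spectral sequence. Indeed, the number of components of $B_n$ is bounded, and hence so is the dimension of $H^0(B_n,R^{2r}f_*\mathbb Q)$. ∎

**Remark 3.2.2.**
(i) For a Lefschetz pencil of quintic threefolds with parameter $t$ and $r=2$ one has $\mathbb V_{\rm fin}=0$. A normal function is then determined up to torsion by its class. Hence the Abel–Jacobi images of the homologically trivial $1$-cycles defined over $\mathbb C(t^{1/p^\infty})$ span a group of finite rank.

(ii) The proof uses only that the classes are Tate vectors. It applies equally to absolute Hodge classes and to classes of higher Chow cycles.

## 3.3 Application to Kummer twists

We finally apply the main result to convolutions. Sheaves now have coefficients in $\bar{\mathbb Q}_p$. A local system is called de Rham if the $\mathbb Q_p$-local system underlying a model over a finite extension of $\mathbb Q_p$ is de Rham. For a character $\chi$ of finite order of $\mathbb Z_p(1)$ let $L_\chi$ be the associated Kummer sheaf. "Almost all" means all but finitely many such $\chi$.

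For a perverse sheaf $\mathcal F$ on $\mathbb G_{m,k}$ put
$$H_\chi(\mathcal F):=H^0(\bar{\mathbb G}_m,\mathcal F\otimes L_\chi).$$
For almost all $\chi$ the cohomology in other degrees vanishes, and $H_\chi(\mathcal F)$ agrees with its compactly supported version.

**Proposition 3.3.1.** *Let $\mathcal F$ be a perverse sheaf on $\mathbb G_{m,k}$ which is de Rham on a dense open subset. Let $\delta(\mathcal F)$ be the number of its punctual geometric constituents, counted with multiplicity. Then $\dim\mathrm{Tate}(H_\chi(\mathcal F))\le\delta(\mathcal F)$ for almost all $\chi$.*

*Proof.* After enlarging $k$, we can filter $\mathcal F$ so that the graded pieces are geometrically semisimple and isotypic. By left exactness of $\mathrm{Tate}$ it suffices to treat one such piece.

If the piece is punctual, the bound is the full dimension of $H_\chi$. If it is lisse on $\mathbb G_m$, then $H_\chi=0$ for almost all $\chi$. Otherwise it is the middle extension of a non-Kummer de Rham local system $W$ on some $U$. Then $H_\chi$ embeds into $H^1(\bar U,W\otimes L_\chi)$, and Thm. 3.1.1 applies. ∎

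**Theorem 3.3.2.** *Let $V,V'$ be geometrically irreducible non-Kummer de Rham local systems on $U$, and let $\mathcal F,\mathcal F'$ be their middle extensions to $\mathbb G_m$. For almost all $\chi$*
$$\dim\mathrm{Tate}\big(\mathrm{Hom}(H_\chi(\mathcal F),H_\chi(\mathcal F'))\big)\le\#\{x\in\bar k^\times:\ x_*\mathcal F\simeq\mathcal F'\text{ over }\bar k\},$$
*where $x_*$ denotes multiplicative translation. In particular:*

*(i) If for infinitely many $\chi$ there is a nonzero map $H_\chi(\mathcal F)\to H_\chi(\mathcal F')$ which commutes with an open subgroup of $G$, then $V'$ is geometrically a translate of $V$.*

*(ii) If $V$ is not geometrically isomorphic to a nontrivial translate of itself, then for almost all $\chi$ the only endomorphisms of $H_\chi(\mathcal F)$ commuting with an open subgroup of $G$ are the scalars.*

*Proof.* Let $\mathcal F^\vee$ be the pullback of the Verdier dual of $\mathcal F$ under $t\mapsto t^{-1}$. Let $\mathcal G$ be the zeroth perverse cohomology sheaf of the multiplicative convolution $\mathcal F^\vee*\mathcal F'$, formed with the ordinary direct image. By Poincaré duality and the Künneth formula,
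$$\mathrm{Hom}(H_\chi(\mathcal F),H_\chi(\mathcal F'))\simeq H_\chi(\mathcal G)$$
for almost all $\chi$, equivariantly for an open subgroup of $G$.

By generic base change, the stalk of $\mathcal G$ at a general point embeds into the first cohomology of an open curve with coefficients in the tensor product of $V'$ and a translate of $V^\vee(1)$. By (D2) and (D1), $\mathcal G$ is de Rham on a dense open subset. So Prop. 3.3.1 applies, and it remains to compute $\delta(\mathcal G)$.

Perverse sheaves on $\bar{\mathbb G}_m$ modulo those of Euler characteristic zero form a Tannakian category under convolution, in which $\mathcal F^\vee$ is the dual of $\mathcal F$ (cf. [Ga-Lo], 3.7, and [Kr]). The objects $\mathcal F$ and $\mathcal F'$ are simple, so $\mathcal G$ is semisimple in this category by Chevalley's theorem. The multiplicity of the skyscraper $\delta_x$ in $\mathcal G$ is therefore
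$$\dim\mathrm{Hom}(\delta_x,\mathcal F^\vee*\mathcal F')=\dim\mathrm{Hom}(x_*\mathcal F,\mathcal F').$$
This equals $1$ if $x_*\mathcal F\simeq\mathcal F'$ and $0$ otherwise. ∎

## Bibliography

[Be] L. Berger, *Elliptic curves with bounded ranks in function field towers*, arXiv:1105.6083.

[Br] O. Brinon, *Représentations cristallines dans le cas d'un corps résiduel imparfait*, Ann. Inst. Fourier 56 (2006).

[Cl] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS 58 (1983).

[Co] R. Coleman, *Division values in local fields*, Invent. Math. 53 (1979).

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DLLZ] H. Diao, K.-W. Lan, R. Liu, X. Zhu, *Logarithmic Riemann–Hilbert correspondences for rigid varieties*, J. Amer. Math. Soc. 36 (2023).

[Dw] B. Dwork, *On the Boyarsky principle*, Amer. J. Math. 105 (1983).

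[El] J. Ellenberg, *Selmer groups and Mordell–Weil groups of elliptic curves over towers of function fields*, Compos. Math. 142 (2006).

[Ep] H. Epp, *Eliminating wild ramification*, Invent. Math. 19 (1973).

[Fa-Fo] L. Fargues, J.-M. Fontaine, *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque 406 (2018).

[Fas] L. Fastenberg, *Mordell–Weil groups in procyclic extensions of a function field*, Duke Math. J. 89 (1997).

[Ga-Lo] O. Gabber, F. Loeser, *Faisceaux pervers $\ell$-adiques sur un tore*, Duke Math. J. 83 (1996).

[Ih] Y. Ihara, *Profinite braid groups, Galois representations and complex multiplications*, Ann. of Math. 123 (1986).

[Ka] K. Kato, *Generalized explicit reciprocity laws*, Adv. Stud. Contemp. Math. 1 (1999).

[Kr] T. Krämer, *Perverse sheaves on semiabelian varieties*, Rend. Semin. Mat. Univ. Padova 132 (2014).

[Li-Zh] R. Liu, X. Zhu, *Rigidity and a Riemann–Hilbert correspondence for $p$-adic local systems*, Invent. Math. 207 (2017).

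[LLZ] K.-W. Lan, R. Liu, X. Zhu, *De Rham comparison and Poincaré duality for rigid varieties*, Peking Math. J. 6 (2023).

[Mon] P. Monsky, *On $p$-adic power series*, Math. Ann. 255 (1981).

[Mor] K. Morita, *Crystalline and semi-stable representations in the imperfect residue field case*, Asian J. Math. 18 (2014).

[MW] *Mordell–Weil groups over unramified abelian extensions of function fields*, arXiv:2612.22835.

[Oh] S. Ohkubo, *The $p$-adic monodromy theorem in the imperfect residue field case*, Algebra Number Theory 7 (2013).

[Sc-Si] R. Schäfke, M. Singer, *Consistent systems of linear differential and difference equations*, J. Eur. Math. Soc. 21 (2019).

[Sche] R. Scheider, *The de Rham realization of the elliptic polylogarithm in families*, Dissertation, Universität Regensburg (2014).

[Scho] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013).

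[Sh] T. Shioda, *An explicit algorithm for computing the Picard number of certain algebraic surfaces*, Amer. J. Math. 108 (1986).

[Si] J. Silverman, *The rank of elliptic surfaces in unramified abelian towers*, arXiv:math/0305028.

[St] P. Stiller, *The Picard numbers of elliptic surfaces with many symmetries*, Pacific J. Math. 128 (1987).

[Ul] D. Ulmer, *Jacobi sums, Fermat Jacobians, and ranks of abelian varieties over towers of function fields*, arXiv:math/0609716.

[Ul-Za] D. Ulmer, Yu. Zarhin, *Ranks of Jacobians in towers of function fields*, arXiv:1002.3318.
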